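\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\WW}{\mathbb W}
\renewcommand{\O}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\bM}{\mathbf M}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Sel}{Sel}

\begin{document}
\title[Non-vanishing of twists of composite order]{Non-vanishing of twists of composite order\\ over a fixed function field}
\author{Claude}
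\date{Autonomous unpublished manuscript}

\begin{abstract}
We study twists of the $L$-function of a Galois representation of $\F_q(t)$, of any degree, by Kummer characters whose order $d$ is not a prime power. The constant field is fixed and the conductor grows. When $q$ is large and the image of the representation has order prime to $q$, we prove that $100\%$ of the twists are non-zero at any given point. For every $q$ we obtain a positive proportion, under a hypothesis which is vacuous for almost all $d$. Both results come from a non-vanishing theorem for twists of prime order which is uniform in the representation being twisted. We give applications to elliptic curves, including an answer, in odd degree, to a question of Ulmer about radical extensions.
\end{abstract}
\maketitle

\section{Introduction}

An $L$-function is expected to vanish at a prescribed point only when there is a reason for it to do so. Over function fields, Ulmer \cite{U} proved a very general result in this direction. Under a tameness hypothesis, a geometrically irreducible Galois representation has a twist of order $d$ with no unforced zero at the point, provided one may enlarge the constant field. In the introduction to \cite{U} he raises the question of what happens when the constant field is fixed and the conductor grows, and in particular whether the non-vanishing twists then have positive density.

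Most of the progress on this question concerns the trivial representation. David, Florea and Lal\'in \cite{DFL} obtained a positive proportion of non-zero central values for Dirichlet characters of fixed order. For quadratic characters, Ellenberg, Li and Shusterman \cite{ELS} obtained a proportion tending to $1$ with $q$. Density one was then proved by Koymans, Pagano and Shusterman \cite{KPS} for $q\equiv1\pmod 8$, and by Shen \cite{Sh} for all odd $q$. These last two papers build on the method of Smith \cite{S}, whose work also underlies the recently announced proof of Goldfeld's conjecture over $\Q$ \cite{OA}.

Smith's method needs all members of the family to be congruent modulo one prime, so it is tied to characters of prime power order. Our subject is the remaining orders. For these we know of no earlier density result at fixed $q$ for representations of arbitrary degree.

Let $F=\F_q(t)$ have characteristic $p$ and absolute Galois group $G$. Let $d$ divide $q-1$, let $\ell$ be a prime dividing $d$, and let $m$ be the prime-to-$\ell$ part of $d$. Let $K$ be a finite extension of $\Q_\ell(\mu_d)$, and let
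\[
\rho:G\to\GL_r(K)
\]
be continuous, irreducible, unramified almost everywhere, and $\iota$-pure of weight $-1$ for some $\iota:\overline\Q_\ell\cong\mathbb C$. Fix an isomorphism $\mu_d(\F_q)\cong\mu_d(K)$, so that $f^{1/d}$ defines a character $\chi_f:G\to\mu_d(K)$. Let $\FF_n$ be the set of monic $d$-th power free polynomials whose radical has degree $n$. Thus $n$ is the degree of the finite part of the conductor of $\chi_f$.

We consider $L(\rho\otimes\chi_f,T)$ at $T=1$. This normalization loses nothing. If a twist of a representation of weight $w$ vanishes at $T_0$, then $T_0$ is an $\ell$-adic unit of weight $-w-1$, and twisting by $T_0^{\deg}$ brings us to the case above. Moreover, by Lafforgue's theorem \cite{L}, the $L$-function of any cuspidal representation of $\GL_r$ over $F$ arises in this way, with $\ell$ at our disposal.

\begin{thm}\label{thm:one}
Suppose that $d$ is not a prime power, that $\ell$ is odd, and that $\rho(G)$ has order prime to $p$. If $q$ exceeds a constant depending only on $d$ and $r[K:\Q_\ell]$, then
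\[
\lim_{n\to\infty}\frac{\#\{f\in\FF_n: L(\rho\otimes\chi_f,1)\ne0\}}{\#\FF_n}=1.
\]
\end{thm}

The next result puts no condition on the size of $q$ or on the ramification of $\rho$.

\begin{thm}\label{thm:pos}
Suppose that $d$ is not a prime power and that one of the following holds:
\begin{enumerate}
\item[(a)] in a suitable basis, the $\Z_\ell$-span of $\mu_d\cdot\rho(G)$ is $M_r(\O_K)$;
\item[(b)] $-1$ is not a power of $\ell$ modulo $m$.
\end{enumerate}
Then the proportion of $f\in\FF_n$ with $L(\rho\otimes\chi_f,1)\neq0$ is bounded away from $0$ for all large $n$.
\end{thm}

If $d$ has two prime factors congruent to $3$ modulo $4$, then one of them is a square modulo the other, and (b) holds with that prime as $\ell$. So for a set of $d$ of density one, Theorem~\ref{thm:pos} applies to every cuspidal $L$-function, every point, and every $q\equiv 1\pmod d$.

To prove these theorems we freeze the part of $\chi_f$ of order $m$ and absorb it into $\rho$. The resulting representation has a conductor as large as that of the characters which remain to be varied. We therefore need a version of Smith's method which is uniform in the representation. This is Theorem~\ref{thm:main}, the main technical result. For elliptic curves it has the following consequences.

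\begin{thm}\label{thm:ell}
Assume $p>3$.
\begin{enumerate}
\item Fix a prime $\ell\mid q-1$ and $\epsilon>0$. There is a constant $C=C(q,\ell,\epsilon)$ with the following property. Let $E/F$ be any elliptic curve with $E[\ell]$ absolutely irreducible, let $N_E$ be the degree of its conductor, and let
\[
n\ge C\bigl(\dim\Sel_\ell(E)+N_E/\log N_E\bigr).
\]
Then the following holds for all but a proportion $\epsilon$ of the monic square free $h$ of degree $n$ prime to the conductor. If $\ell$ is odd, the twist of $L(E,s)$ by the character attached to $h^{1/\ell}$ is non-zero at $s=1$. If $\ell=2$, the quadratic twist $E_h$ has rank at most $1$, and $L(E_h,1)\ne0$ if its root number is $+1$.
\item Let $d>1$ be an odd divisor of $q-1$, and let $E/F$ have $E[\ell]$ absolutely irreducible for all $\ell\mid d$. Then
\[
L(E/F(f^{1/d}),s)\big/L(E/F,s)
\]
is non-zero at $s=1$ for a proportion of $f\in\FF_n$ bounded away from $0$ for large $n$. The proportion tends to $1$ if $q$ is large in terms of $d$ and $p\nmid\ell^2-1$ for all $\ell\mid d$.
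\end{enumerate}
\end{thm}

The condition on $n$ in (1) always holds once $n$ exceeds a constant times $N_E$. When the Selmer group is small, it allows twists whose conductor is an arbitrarily small power of that of $E$; compare \cite{HK}. Part (2) concerns exactly the ratio in Ulmer's question.

We do not settle that question in full. We work over $\F_q(t)$ with $d\mid q-1$, we do not treat the factors of prime power order in Ulmer's ratio for a general $\rho$, and for small $q$ we do not reach density one. Remark~\ref{rem:tors} isolates what is missing on the last point.

Several ideas are borrowed. Taking differences over cubes of primes is due to Smith \cite{S}. The repeated use of the Cauchy--Schwarz inequality in this setting comes from \cite{KS} and \cite{KPS}, and following fixed classes through successive powers of a prime is as in \cite{KPS} and \cite{Sh}. Silent primes appear in work of Mazur and Rubin \cite{MR}. Interpolating twists over a group ring is in the spirit of Kriz and Nordentoft \cite{KN}, and Heisenberg extensions were used to vary the first Cassels--Tate pairing by Morgan \cite{Mo}. Theorem~\ref{thm:one} also uses the bounds on the number of Galois extensions of $F$ found in \cite{ETW} and \cite{LL}.

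Section~\ref{s:simple} describes the argument in an example. Sections~\ref{s:prelim} and~\ref{s:forced} set up what is needed to state the technical theorem in Section~\ref{s:statement}. In Section~\ref{s:local} we cut the family into products of sets of primes, and in Section~\ref{s:matrix} we express the cohomology of all twists in such a product by one matrix. Sections~\ref{s:mono} and~\ref{s:equi} prove that this matrix is equidistributed in a suitable sense. The proofs are completed in Sections~\ref{s:end} and~\ref{s:ell}.

\section{The simplest case}\label{s:simple}

This section is only motivation. Let $E$ be an elliptic curve with $E[3]$ absolutely irreducible. Twist it by the cubic character attached to $P_1\cdots P_k$, where $E$ has no point of order $3$ modulo any $P_i$. These twists all have the same Selmer group modulo $\lambda=\zeta_3-1$, of dimension $a$, say. A twist can vanish at $s=1$ only if a certain $a\times a$ matrix $M$ over $\Z_3[\zeta_3]$ is singular.

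The $j$-th $\lambda$-adic digit of $M$ involves the primes at most $j$ at a time. Pair the term involving $P_1,\dots,P_j$ with a row and a column, and take its difference over a cube in the first $j-1$ primes. The result is the corner entry of the Frobenius of $P_j$ in a Heisenberg extension of $F$. A commutator calculation shows that this entry is in general not determined by the others. So each new digit gives a vector a fresh chance to leave the kernel.

The Heisenberg extension has bounded degree however large $a$ and $N_E$ are. The Riemann hypothesis therefore saves a power of $q^{\deg P_j}$, whereas the choices of rows and columns cost only a power of $3^a$. This is the source of the uniformity.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
A \emph{prime} is a monic irreducible polynomial, identified with a place of $F$. For a finite set of places $S$, let $G_S$ be the largest quotient of $G$ unramified outside $S$, and let $\deg S$ be the sum of the degrees of the places in $S$. We write $S(h)$ for $S$ together with the primes dividing $h$. We fix a decomposition group $D_v$ and a Frobenius element $Fr_v$ at each place.

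Fix a prime $\ell\mid q-1$ and identify $\mu_\ell(\F_q)$ with $\F_\ell$. Kummer theory attaches to $h\in F^\times$ a homomorphism $\kappa_h:G\to\F_\ell$. The Tate dual of an $\F_\ell[G]$-module is its linear dual. Let $\zeta$ be a primitive $\ell$-th root of unity, and put $\O=\Z_\ell[\zeta]$ and $\lambda=\zeta-1$. For $z\in\F_\ell$ put $\be(z)=e^{2\pi iz/\ell}$.

\subsection{Input data}\label{ss:data}
Let $S$ be a finite set of places containing $\infty$. Let $\T$ be a non-zero free $\O$-module of rank at most $r_0$ with a continuous action of $G_S$. Put $W=\T/\lambda\T$. Let $G_W$ and $\overline G$ be the kernel and image of $G\to\GL(W)$, and let $F(W)$ be the fixed field of $G_W$. We call $(\T,S)$ \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $\overline G$ has a cyclic normal subgroup $\langle\sigma\rangle$ of order prime to $\ell$ with $W^\sigma=0$;
\item[(A2)] for every place $v$ and every homomorphism $\eta:D_v\to\F_\ell$, the groups $H^i(D_v,\T\otimes\zeta^\eta)$ are finite.
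\end{enumerate}
By (A1), $H^i(\overline G,W')=0$ for all $i$ and every subquotient $W'$ of $W\oplus W^\vee$. We measure the size of the data by
\[
s=\#S+\dim H^1(G_S,W),\qquad N=2+\deg S+\operatorname{genus}F(W).
\]
Put $\T_h=\T\otimes\zeta^{\kappa_h}$. The pair $(\T_h,S(h))$ is again admissible, with the same $W$. Adding one prime to $S$ increases $s$ by at most $r_0+1$.

Through \ref{ss:proofmain}, implied constants depend only on $q$, $\ell$, $r_0$ and the integer $k$ introduced below. They do not depend on $(\T,S)$.

\begin{lemma}\label{lem:s}
If $\gamma$ is the genus of the field cut out by the semisimplification of $W$, then $s\ll\gamma+\#S$.
\end{lemma}

\begin{proof}
Apply inflation and restriction to each simple factor of $W$. The field in question has bounded degree over $F$. By Kummer theory, its $\F_\ell$-valued characters unramified outside $S$ form a space of dimension $2\gamma+O(\#S)$ at most.
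\end{proof}

\subsection{Silent primes}
A prime $P\notin S$ is \emph{silent} if $Fr_P$ has no non-zero fixed vector in $W$. Local duality and the local Euler characteristic formula then give $H^*(D_P,W)=H^*(D_P,W^\vee)=0$. The same vanishing holds for any successive extension of copies of $W$ or of $W^\vee$.

\subsection{Full classes}
A class $c\in H^1(G,W)$ restricts to an equivariant homomorphism $G_W\to W$, and by (A1) this restriction determines $c$. The same is true for $W^\vee$. We call $c$ \emph{full} if $c(G_W)=W$. A class with values in $\T$ is called full if its reduction is full.

\begin{lemma}\label{lem:full}
Let $V$ be an irreducible representation of $G_S$ over $\Q_\ell(\zeta)$ all of whose stable lattices satisfy \textup{(A1)}. If $H^1(G_S,V)\ne0$, then $H^1(G_S,\T)$ contains a full class for some stable lattice $\T$.
\end{lemma}

\begin{proof}
Choose $g_0\in G$ none of whose eigenvalues on $V$ reduces to $1$. A non-zero class is represented by a cocycle $c$ with $c(g_0)=0$. The $\O$-span $\T$ of its values is a stable lattice. The image of $c$ in $W'=W/c(G_W)$ is a cocycle on $\overline G$, hence a coboundary. It vanishes at $g_0$, so it is zero. Since its values span $W'$, we get $W'=0$.
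\end{proof}

\subsection{The Chebotarev theorem}\label{ss:cheb}
We use the following form of \cite[6.4.8]{FJ}. Let $L/F$ be Galois of genus $\gamma_L$, and let $\Phi$ be a class function on $\gal(L/F)$ with $|\Phi|\le1$. The sum of $\Phi(Fr_P)$ over the unramified primes of degree $n$ is
\[
\frac{q^n}{n}\,\overline\Phi_n+O\bigl(([L:F]+\gamma_L)q^{n/2}\bigr).
\]
Here $\overline\Phi_n$ is the mean of $\Phi$ on the coset of the geometric Galois group determined by $n$.

\section{Forced degeneracy}\label{s:forced}

Invariant forms on $W$ impose symmetries on the matrices we shall study. Let $\delta_j$ be the dimension of the space of $G$-invariant bilinear forms $b:W\times W\to\F_\ell$ with $b(w,z)=(-1)^{j+1}b(z,w)$. It depends only on the parity of $j$.

For $c\in H^1(G,W)$ and $c'\in H^1(G,W^\vee)$, we call the pair $(c,c')$ \emph{$j$-degenerate} if
\[
\langle c(g),c'(h)\rangle+(-1)^j\langle c(h),c'(g)\rangle=0\qquad\text{for all }g,h\in G_W.
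\]

\begin{lemma}\label{lem:deg}
Let $c$ be full. The $c'$ for which $(c,c')$ is $j$-degenerate form a subspace of dimension at most $\delta_j$. If $\ell$ is odd and $c'\neq0$, then $(c,c')$ is not both $j$-degenerate and $(j+1)$-degenerate.
\end{lemma}

\begin{proof}
Suppose $(c,c')$ is $j$-degenerate. Since $c(G_W)=W$, the condition $c(g)=0$ with $g\in G_W$ forces $c'(g)=0$. Thus $c'=\beta\circ c$ on $G_W$ for a unique equivariant $\beta:W\to W^\vee$. The form $\langle w,\beta z\rangle$ has the stated symmetry and determines $c'$. For odd $\ell$, a form which is both symmetric and skew is zero.
\end{proof}

\section{Statement of the main technical theorem}\label{s:statement}

Let $\HH_n(S)$ be the set of monic square free polynomials of degree $n$ with no prime factor in $S$. For $e\ge1$, call $h\in\HH_n(S)$ \emph{$e$-exceptional} if $H^1(G_{S(h)},\T_h)$ has $\O$-rank at least $e$ and contains a full class.

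\begin{thm}\label{thm:main}
Given $q$, $\ell$, $r_0$ and $\epsilon>0$, there is a constant $C$ with the following property. For every admissible $(\T,S)$, the proportion of $e$-exceptional $h$ in $\HH_n(S)$ is less than $\epsilon$ in each of these cases:
\begin{enumerate}
\item[(i)] $\ell$ is odd, $e=1$, and $n\ge C(s^2+\log N)$;
\item[(ii)] $\delta_1+\delta_2<2e$ and $n\ge C(s+\log N)$.
\end{enumerate}
\end{thm}

\section{Local conditions}\label{s:local}

\subsection{Grids}
A \emph{grid} for $(\T,S)$ is a product $X=X_1\times\dots\times X_k$ of the following kind. The set $X_i$ consists of all silent primes $P$ of some degree $n_i$ for which the $\kappa_v(Fr_P)$, for $v\in S\setminus\{\infty\}$, take prescribed values. The $n_i$ are distinct, and $\#X_i\ge q^{3n_i/4}$.

By the $\ell$-th power reciprocity law, the ratio of two elements of $X_i$ is an $\ell$-th power in $F_v$ for every finite $v\in S$. The same holds at $\infty$, since both are monic of the same degree.

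\begin{prop}\label{prop:grid}
Given $k$ and $\epsilon$, there are $\theta>0$ and $C$ such that the following holds for $n\ge C(s+\log N)$. After removing a proportion at most $\epsilon$ of its elements, $\HH_n(S)$ is a disjoint union of sets $\{h_0x_1\cdots x_k:x\in X\}$. In each of these, $h_0$ has at most $(\log n)^2$ prime factors, and $X$ is a grid for $(\T_{h_0},S(h_0))$ with all $n_i\ge\theta n$.
\end{prop}

\begin{proof}
Here $o(1)$ denotes a quantity tending to $0$ as $C\to\infty$ with $\theta$ fixed. The generating series of $\#\HH_n(S)$ is
\[
\frac{1-qT^2}{1-qT}\prod_{v\in S\setminus\{\infty\}}(1+T^{\deg v})^{-1}.
\]
Moving the contour to $|T|=q^{-1/2}$ gives
\[
\#\HH_n(S)=(1-q^{-1})q^n\prod_{v\in S\setminus\{\infty\}}(1+q^{-\deg v})^{-1}+O(3^{\#S}q^{n/2}).
\]
Let $D$ be a product of one or two distinct primes outside $S$, each of degree at most $n/8$. Applying the formula to $S$ and to $S(D)$, we find that $D$ divides a random $h$ with probability $(1+o(1))\prod_{P\mid D}(q^{\deg P}+1)^{-1}$. In particular, $h$ has $O(\log n)$ prime factors on average.

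Let $\mathcal P$ be the set of silent primes with degree in $[\theta n,n/8]$. By (A1) and \ref{ss:cheb}, there are $\gg q^\nu/\nu$ silent primes of degree $\nu$ for every $\nu$ in this range lying in a certain residue class of bounded modulus. The same bound holds for any $\nu$ in the range for which there is one such prime. Hence $\sum_{P\in\mathcal P}q^{-\deg P}\asymp\log(1/\theta)$ for small $\theta$.

By Chebyshev's inequality, if $\theta$ is small then $h$ has at least $k$ factors in $\mathcal P$ with probability at least $1-\epsilon/2$. With probability $1-o(1)$, its factors in $\mathcal P$ have distinct degrees and it has at most $(\log n)^2$ prime factors in all.

For such an $h$, let $x_1,\dots,x_k$ be the $k$ factors in $\mathcal P$ of largest degree, in decreasing order, and let $h_0$ be the cofactor. When $h_0$ and the degrees $n_i$ are fixed, the $x_i$ range independently over all silent primes of degree $n_i$. Partition each of these $k$ sets according to the values $\kappa_v(Fr_P)$ for finite $v\in S(h_0)$. There are at most $\ell^{\#S(h_0)}$ parts, so those with fewer than $q^{3n_i/4}$ elements make up a proportion $o(1)$. Discarding them gives the result.
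\end{proof}

\section{Twisted cohomology and a matrix on $X$}\label{s:matrix}

\subsection{The group ring}
In Sections~\ref{s:matrix}--\ref{s:equi} we fix an admissible $(\T,S)$ and a grid $X$ for it. Put $\Sigma=S\cup\bigcup_iX_i$, and write $\T_x=\T_{x_1\cdots x_k}$ for $x\in X$.

Fix $x^0\in X$. For $P\in X_i$ put $\eta_P=\kappa_P-\kappa_{x_i^0}$. This character of $G_\Sigma$ vanishes on $D_v$ for every $v\in S$. Consider the local ring
\[
\Lambda=\O[y_P:P\in\Sigma\setminus S]\big/\bigl((1+y_P)^\ell-1\bigr),
\]
and let $g\in G_\Sigma$ act on it as multiplication by $\prod_P(1+y_P)^{\eta_P(g)}$. For a finitely generated $\Lambda$-module $B$ put $\T_B=\T_{x^0}\otimes_\O B$.

Each $x\in X$ gives a homomorphism $\Lambda\to\O$ sending $y_{x_1},\dots,y_{x_k}$ to $\lambda$ and the other variables to $0$. If $\O_x$ is the resulting module, then $\T_{\O_x}=\T_x$.

\subsection{A Selmer complex}
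For $v\in S$ let $L_v$ be the complex $\T_{x^0}\to Z^1(D_v,\T_{x^0})$, in degrees $0$ and $1$. Its terms are finite free $\O$-modules. Since $D_v$ acts trivially on $\Lambda$, we may follow \cite{N} and define
\[
C(B)=\operatorname{Cone}\Bigl(C^\bullet(G_\Sigma,\T_B)\oplus\bigoplus_{v\in S}L_v\otimes_\O B\longrightarrow\bigoplus_{v\in S}C^\bullet(D_v,\T_B)\Bigr)[-1].
\]
This is an exact functor of $B$. Omitting the $L_v$ gives a subcomplex $C_c(B)$ and an exact sequence
\begin{equation}\label{eq:seq}
0\to C_c(B)\to C(B)\to\bigoplus_{v\in S}L_v\otimes B\to0.
\end{equation}
In particular $H^2(C_c(B))\to H^2(C(B))$ is surjective.

Suppose $\lambda B=0$. Then $\T_B$ is a successive extension of copies of $W$, so it has no local cohomology at the primes of $\Sigma\setminus S$. Hence $C_c(B)$ computes the cohomology of $G_\Sigma$ with compact supports. Poitou--Tate duality \cite[Ch.~5]{N} then identifies the dual of $H^i(C_c(B))$ with $H^{3-i}(G_\Sigma,\T_B^\vee)$, functorially in $B$.

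\begin{prop}\label{prop:matrix}
There are an integer $a\le s$ and an $a\times a$ matrix $\bM$, with entries in the maximal ideal of $\Lambda$, such that $C(B)$ is functorially quasi-isomorphic to $\bM:B^a\to B^a$, placed in degrees $1$ and $2$. Moreover:
\begin{enumerate}
\item the columns in $\F_\ell^a$ inject into $H^1(G_\Sigma,W)$, and the rows inject into $H^1(G_\Sigma,W^\vee)$;
\item if $M(x)$ is the specialization of $\bM$ at $x$, then $\ker M(x)=H^1(G_\Sigma,\T_x)$, compatibly with reduction modulo $\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $H^0(L_v/\lambda)=W^{D_v}$, and $H^1(L_v/\lambda)=H^1(D_v,\T_{x^0})/\lambda$ injects into $H^1(D_v,W)$. The long exact sequence of the cone shows that $H^0(C(\F_\ell))=W^G=0$ and that $H^1(C(\F_\ell))$ injects into $H^1(G_\Sigma,W)$. The last group equals $H^1(G_S,W)$, because the added primes are silent.

By \eqref{eq:seq} and duality, $H^i(C(\F_\ell))=0$ for $i\ge3$, and the dual of $H^2(C(\F_\ell))$ injects into $H^1(G_\Sigma,W^\vee)$. The global and local Euler characteristics of $W$ vanish, and so does that of $L_v$, by (A2). So $H^1(C(\F_\ell))$ and $H^2(C(\F_\ell))$ have the same dimension $a\le s$.

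The cohomology of $C(B)$ is finitely generated and vanishes in degrees above $3$. Choose a minimal complex $Q$ of finite free $\Lambda$-modules, bounded above, with a quasi-isomorphism to $C(\Lambda)$. The cohomology of the cone of $Q\otimes B\to C(B)$ vanishes for free $B$, and for all $B$ in large degrees. By descending induction on the degree it always vanishes. Taking $B=\F_\ell$ shows that $Q$ has the stated form.

Finally, $L_v\to C^\bullet(D_v,\T_{x^0})$ is an isomorphism on $H^0$ and $H^1$. This gives $H^1(C(\O_x))=H^1(G_\Sigma,\T_x)$.
\end{proof}

From now on we regard a column $c$ or a row $c'$ over $\F_\ell$ also as a cohomology class.

\subsection{The digits of $M(x)$}\label{ss:digits}
Write $\bM$ as a polynomial of degree less than $\ell$ in each $y_P$. For $I\subset\{1,\dots,k\}$, let $A_I(x)$ be the reduction modulo $\lambda$ of the coefficient of $\prod_{i\in I}y_{x_i}$. It depends only on the $x_i$ with $i\in I$, and $A_\emptyset=0$. Write $A_j$ for $A_{\{1,\dots,j\}}$.

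The only monomial of degree at most $j$ which involves all of $y_{x_1},\dots,y_{x_j}$ is their product. Therefore
\begin{equation}\label{eq:digit}
M(x)\equiv\lambda^jA_j(x)+\sum_{i=1}^jM_{j,i}(x)\pmod{\lambda^{j+1}},
\end{equation}
where $M_{j,i}(x)$ does not depend on $x_i$. Also $M(x)\equiv0\pmod\lambda$.

\section{Monodromy groups}\label{s:mono}

Fix $j$ with $1\le j\le k$, a column $c$ and a row $c'$. A \emph{cube} is a product $\prod_{i<j}\{x_i,x_i'\}$ with $x_i\ne x_i'$ in $X_i$. Call it \emph{flat} if $A_Ic$ and $c'A_I$ are constant on its vertices for every $I\subset\{1,\dots,j-1\}$. For $P\in X_j$, let $\Delta(P)\in\F_\ell$ be the iterated difference over the cube of the function $c'A_j(\,\cdot\,,P)c$. When $j=1$ this is just $c'A_1(P)c$.

\begin{prop}\label{prop:cube}
If $(c,c')$ is not $j$-degenerate, then for every flat cube
\[
\Bigl|\sum_{P\in X_j}\be(\Delta(P))\Bigr|\ll\ell^{s}\Bigl(N+\sum_in_i\Bigr)q^{n_j/2}.
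\]
\end{prop}

The proof occupies the rest of this section.

\subsection{Lifting the classes}
Let $R=\F_\ell[y_1,\dots,y_{j-1}]/(y_1^2,\dots,y_{j-1}^2)$, and put $Y=y_1\cdots y_{j-1}$. Map $\Lambda$ to $R$ by sending $y_{x_i'}$ to $y_i$, sending $y_{x_i}$ to $-y_i$, and sending $\lambda$ and the other variables to $0$. Put $\WW=\T_R=W\otimes R$.

Let $\bM_R$ be the image of $\bM$. Its coefficient of $\prod_{i\in I}y_i$ is the difference of $A_I$ in the directions $I$. So flatness gives $\bM_Rc=0$ and $c'\bM_R=0$.

The first equation makes $c$ an element of $H^1(C(R))$. Let $\bc:G_\Sigma\to\WW$ be the global component of a cocycle representing it. The second equation shows that multiplying by $c'$ and taking the coefficient of $Y$ defines a linear form $\xi$ on $H^2(C(R))$. By duality, the pull-back of $\xi$ to $H^2(C_c(R))$ is given by a cocycle $\bc':G_\Sigma\to\WW^\vee$.

By functoriality, the class of $\bc$ maps to $c$ under $\WW\to W$. The class of $\bc'$ maps to $c'$ under the map $\WW^\vee\to W^\vee$ dual to $W\cong Y\WW\subset\WW$.

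\subsection{A cochain}
The class $\bc\cup\bc'\in H^2(G_\Sigma,\F_\ell)$ is locally trivial. At silent primes this is clear. At $v\in S$, the restriction of $\bc$ comes from $H^1(L_v\otimes R)$. Its image in $H^2(C_c(R))$ therefore dies in $H^2(C(R))$, and so pairs to zero with $\bc'$. That pairing is $\pm\inv_v(\bc\cup\bc')$.

The ring of $\Sigma$-integers has trivial class group, so a locally trivial class in $H^2(G_\Sigma,\F_\ell)$ is zero. Hence $\bc\cup\bc'=\partial\phi$ for some cochain $\phi:G_\Sigma\to\F_\ell$.

For $v\in\Sigma\setminus S$ there is a unique $t_v\in\WW$ with $\bc|_{D_v}=\partial t_v$. Then
\[
\psi_v=\phi|_{D_v}-t_v\cup\bc'
\]
is a homomorphism $D_v\to\F_\ell$. Adding a linear combination of the $\kappa_v$ to $\phi$, we arrange that every $\psi_v$ is unramified.

\begin{lemma}\label{lem:rec}
For $P\in X_j$ we have $\Delta(P)=\pm\bigl(\psi_P(Fr_P)-\psi_{x_j^0}(Fr_{x_j^0})\bigr)$, with a sign independent of $P$.
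\end{lemma}

\begin{proof}
Map $\Lambda$ to $R[y]/(y^2)$ as before, except that now $y_P\mapsto y$. The image of $\bM$ has the form $\bM_R+y\bM'$, and $\Delta(P)$ is the coefficient of $Y$ in $c'\bM'c$. Thus $\Delta(P)$ is the value of $\xi$ on the image of $c$ under the connecting map of
\[
0\to R\xrightarrow{\ y\ }R[y]/(y^2)\to R\to0.
\]

We compute that map on cochains. Since $\eta_P$ vanishes on $D_v$ for $v\in S$, the image of $c$ is represented by the cocycle of $C_c(R)$ with global component $\alpha=\eta_P\cup\bc$ and local components $\beta_v=0$ for $v\in S$. At $v\in\Sigma\setminus S$ we have $\alpha|_{D_v}=\partial\beta_v$ with $\beta_v=-\eta_P\cup t_v$.

The Poitou--Tate pairing of this class with $\bc'$ is
\[
\pm\sum_{v\in\Sigma}\inv_v(\beta_v\cup\bc'-\varepsilon),
\]
where $\varepsilon$ is any global cochain with $\partial\varepsilon=\alpha\cup\bc'$. Take $\varepsilon=-\eta_P\cup\phi$. The terms with $v\in S$ vanish, and the others are $\inv_v(\eta_P\cup\psi_v)$. As $\psi_v$ is unramified, such a term equals $\operatorname{ord}_v(P/x_j^0)\,\psi_v(Fr_v)$, up to a universal sign.
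\end{proof}

\subsection{The Heisenberg representation}
The equations satisfied by $\bc$, $\bc'$ and $\phi$ say that
\[
\tau(g)=\begin{pmatrix}1&-\langle\bc(g),g\,\cdot\,\rangle&\phi(g)\\0&g&\bc'(g)\\0&0&1\end{pmatrix}
\]
is a representation of $G_\Sigma$ on $\F_\ell\oplus\WW^\vee\oplus\F_\ell$.

It is unramified outside $S$ and the primes $x_i,x_i'$. Indeed, at any other $v\in\Sigma$ the module $\WW$ is unramified, the cocycles $\bc$ and $\bc'$ are local coboundaries, and $\psi_v$ is unramified.

Suppose $g$ has no non-zero fixed vector in $W$, and put
\[
\Psi(g)=\phi(g)-\langle(g-1)^{-1}\bc(g),\bc'(g)\rangle.
\]
The generalized $1$-eigenspace of $\tau(g)$ is an extension of $\F_\ell$ by $\F_\ell$, and $\Psi(g)$ is the off-diagonal entry of $\tau(g)$ on it. So $\Psi$ is a class function. We have $\Psi(Fr_P)=\psi_P(Fr_P)$.

\begin{lemma}\label{lem:comm}
There is a commutator $z\in G$ such that $\tau(z)$ differs from the identity exactly in its upper right corner.
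\end{lemma}

\begin{proof}
Let $G_1$ be the kernel of the action on $\WW$. For $g,h\in G_1$, the matrix $\tau([g,h])$ differs from the identity only in the corner, where its entry is
\[
\pm\bigl(\langle\bc(g),\bc'(h)\rangle-\langle\bc(h),\bc'(g)\rangle\bigr).
\]
So we must show that the $G$-submodule $\mathbb J=(\bc,\bc')(G_1)$ of $\WW\oplus\WW^\vee$ is not isotropic for the standard alternating form.

Let $J=(c,c')(G_W)\subset W\oplus W^\vee$. The cokernel of $\mathbb J\to J$ is an equivariant quotient of $G_W/G_1$. The latter embeds in $R^\times$, so $G$ acts trivially on it by conjugation. By (A1), $J$ has no trivial constituent. Hence $\mathbb J\to J$ is surjective.

A suitable inertia element $g_i$ at $x_i'$ acts on $\WW$ as $1+y_i$. The operator $U=\prod_{i<j}(g_i-1)$ preserves $\mathbb J$. It acts on $\WW$ as $Y$, and on $\WW^\vee$ as the transpose of $(-1)^{j-1}Y$. Let $(\mathbf w_1,\mathbf w_1')$ and $(\mathbf w_2,\mathbf w_2')$ in $\mathbb J$ lift $(w_1,w_1')$ and $(w_2,w_2')$ in $J$. Then
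\[
\langle U\mathbf w_1,\mathbf w_2'\rangle-\langle\mathbf w_2,U\mathbf w_1'\rangle=\langle w_1,w_2'\rangle+(-1)^j\langle w_2,w_1'\rangle.
\]
Since $(c,c')$ is not $j$-degenerate, the right side is not identically zero.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cube}}
Let $L$ be the field cut out by $\tau$ and the $\kappa_v$ for finite $v\in S$. Then $[L:F]\ll\ell^s$. The extension $L/F(W)$ has $\ell$-power degree, so it is tame. The Riemann--Hurwitz formula gives $\gamma_L\ll\ell^s(N+\sum n_i)$.

The set $X_j$ consists of the primes of degree $n_j$ outside $S$ whose Frobenius lies in a conjugation invariant subset $\mathcal C\subset\gal(L/F)$. This subset is defined by the action on $W$ and the values of the $\kappa_v$.

Let $z$ be as in Lemma~\ref{lem:comm}. Multiplication by $z$ preserves $\mathcal C$ and each coset of the geometric Galois group, and it adds a non-zero constant to $\Psi$. Hence $1_{\mathcal C}\,\be(\pm\Psi)$ has mean zero on each coset. The proposition follows from Lemma~\ref{lem:rec} and \ref{ss:cheb}.\qed

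\section{Equidistribution}\label{s:equi}

Let $\EE$ and $\Pr$ refer to the uniform measure on $X$. For each $j$, choose an additive character $\be_j$ of $\O/\lambda^{j+1}$ with $\be_j(\lambda^jz)=\be(z\bmod\lambda)$. A \emph{level $j$ set} is a fiber of a map $x\mapsto\pi(M(x)\bmod\lambda^j)$, where $\pi$ is any homomorphism from the additive group of matrices to a finite abelian group.

\begin{prop}\label{prop:equi}
There is a constant $C_1=C_1(q,\ell,r_0,k)$ with the following property. Put
\[
\epsilon_0=C_1\,\ell^{C_1s}\Bigl(N+\sum_in_i\Bigr)q^{-\min_in_i/2^{k+1}}.
\]
Let $1\le j\le k$. Let $u$ and $u'$ be a column and a row over $\O$ whose reductions $c,c'$ do not form a $j$-degenerate pair. Then for every level $j$ set $\mathcal Y$,
\[
\bigl|\EE\,1_{\mathcal Y}(x)\,\be_j(u'M(x)u)\bigr|\le\epsilon_0.
\]
\end{prop}

\begin{proof}
The function $1_{\mathcal Y}$ is an average of additive characters of $M(x)\bmod\lambda^j$, with coefficients of absolute value $1$. Fix $x_{j+1},\dots,x_k$. By \eqref{eq:digit}, it is enough to bound the mean over $X_1\times\dots\times X_j$ of $\varphi\,b_1\cdots b_j$. Here $\varphi=\be(c'A_jc)$, and each $b_i$ has absolute value $1$ and does not depend on $x_i$.

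Partition $X_1\times\dots\times X_{j-1}$ according to the values of all the $A_Ic$ and $c'A_I$ with $I\subset\{1,\dots,j-1\}$. There are at most $\ell^{2^ja}$ parts. For one part $\mathcal B$, apply the Cauchy--Schwarz inequality once in each variable. This removes the $b_i$ and gives
\[
\bigl|\EE\,1_{\mathcal B}\,\varphi\,b_1\cdots b_j\bigr|^{2^j}\le
\mathop{\EE}_{(x_i,x_i')_{i<j}}1\Bigl[\prod_{i<j}\{x_i,x_i'\}\subset\mathcal B\Bigr]\,\Bigl|\mathop{\EE}_{P\in X_j}\be(\Delta(P))\Bigr|^2.
\]
The terms with some $x_i=x_i'$ contribute at most $\sum_i1/\#X_i$. Every other non-zero term comes from a flat cube, so Proposition~\ref{prop:cube} applies to it. Since $\#X_i\ge q^{3n_i/4}$, the right side is
\[
\ll\ell^{2s}\Bigl(N+\sum_in_i\Bigr)^2q^{-\min_in_i/2}.
\]
Now take $2^j$-th roots and sum over $\mathcal B$.
\end{proof}

\section{End of the proofs of the main theorems}\label{s:end}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:proofmain}
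We first work on one grid, with $k$ even. If $x_1\cdots x_k$ is $e$-exceptional, then by Proposition~\ref{prop:matrix} the module $\ker M(x)$ has rank at least $e$ and contains a vector with full reduction.

Let $u$ be a column over $\O$ whose reduction $c$ is full, and put
\[
P_j(u)=\Pr[M(x)u\equiv0\bmod\lambda^j].
\]
Then $P_1(u)=1$. The event defining $P_j(u)$ is a level $j$ set. On it, we detect the vanishing of the next digit by averaging $\be_j(u'M(x)u)$ over lifts $u'$ of the $\ell^a$ rows $c'$. By Lemma~\ref{lem:deg}, at most $\ell^{\delta_j}$ rows are $j$-degenerate with $c$. So Proposition~\ref{prop:equi} gives
\begin{equation}\label{eq:step}
P_{j+1}(u)\le\min(1,\ell^{\delta_j-a})P_j(u)+\epsilon_0\qquad(1\le j\le k).
\end{equation}

\emph{Case} (ii). Since $\delta_j\le r_0^2$, we may assume $e\le r_0^2+1$. Count the $u\in(\O/\lambda^{k+1})^a$ with full reduction and $M(x)u\equiv0$. By \eqref{eq:step}, their mean number is at most
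\[
\ell^{a+k(\delta_1+\delta_2)/2}+k\,\ell^{(k+1)a}\epsilon_0.
\]
Suppose $x$ is exceptional, and let $u_0\in\ker M(x)$ have full reduction. Every vector in $u_0+\lambda\ker M(x)+\lambda^k\O^a$ is counted. As the kernel is saturated, this gives at least $\ell^{e(k-1)+a}$ vectors. Using $\delta_1+\delta_2\le2e-1$, we find that the proportion of exceptional $x$ is at most
\begin{equation}\label{eq:ii}
\ell^{e-k/2}+k\,\ell^{ka}\epsilon_0.
\end{equation}

\emph{Case} (i). Let $Z_j(x)$ be the space of reductions of columns $u$ with $M(x)u\equiv0\bmod\lambda^j$. Define $Z_j'(x)$ in the same way with rows. These spaces decrease with $j$, and by the theory of elementary divisors they have the same dimension.

Fix a full $c$ and put $p_j=\Pr[c\in Z_j(x)]$. Since $M(x)\equiv0\bmod\lambda$, we have $p_2=P_2(u)$ for any lift $u$ of $c$. Hence $p_2\le\ell^{\delta_1-a}+\epsilon_0$.

Let $\mathcal E_j$ be the event that $c\in Z_j(x)$ and that some $c'\in Z'_j(x)$ is not $j$-degenerate with $c$. It is a union of at most $\ell^{ja^2}$ fibers of $M(x)\bmod\lambda^j$. On one such fiber, choose $c'$ and lifts $u,u'$ with $M(x)u\equiv0$ and $u'M(x)\equiv0$ modulo $\lambda^j$.

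If $c\in Z_{j+1}(x)$, then $u$ differs by a multiple of $\lambda$ from a vector killed by $M(x)$ modulo $\lambda^{j+1}$. It follows that $u'M(x)u\equiv0\bmod\lambda^{j+1}$. Apply Proposition~\ref{prop:equi} to the non-zero multiples of $c'$ and sum over the fibers. With $\epsilon_1=\ell^{ka^2}\epsilon_0$, we get
\[
\Pr[\mathcal E_j\text{ and }c\in Z_{j+1}(x)]\le\ell^{-1}\Pr[\mathcal E_j]+\epsilon_1.
\]
As $\ell\geq3$, this implies $p_j-p_{j+1}\ge\frac23\Pr[\mathcal E_j]-\epsilon_1$.

If $c\in Z_{j+1}(x)$, then $Z'_{j+1}(x)$ contains a non-zero row, so $x\in\mathcal E_j\cup\mathcal E_{j+1}$ by Lemma~\ref{lem:deg}. Therefore, for $j<k$,
\[
p_j-p_{j+2}\ge\tfrac23p_{j+1}-2\epsilon_1\ge\tfrac23p_{j+2}-2\epsilon_1.
\]
Iterating gives $p_k\le(3/5)^{k/2-1}p_2+3\epsilon_1$. Summing over the full $c$, we find that the proportion of exceptional $x$ is at most
\begin{equation}\label{eq:i}
(3/5)^{k/2-1}\ell^{r_0^2}+4\,\ell^{ka^2+a}\epsilon_0.
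\end{equation}

\emph{Conclusion.} Choose $k$ so that the first terms of \eqref{eq:ii} and \eqref{eq:i} are less than $\epsilon/3$. Apply Proposition~\ref{prop:grid} with $\epsilon/3$. For each resulting pair $(\T_{h_0},S(h_0))$, the quantities $s$ and $N$ have grown by at most $(r_0+1)(\log n)^2$ and $n$ respectively. Moreover $\min n_i\ge\theta n$ and $\sum n_i\le n$. So in either case, the second term of the relevant bound is less than $\epsilon/3$ once $C$ is large.\qed

\subsection{From $L$-functions to cohomology}\label{ss:L}
We return to the notation of the introduction, allowing $d$ to be a prime power. We normalize $\zeta$ so that $\chi_h^{d/\ell}=\zeta^{\kappa_h}$. Let $S_\rho$ consist of $\infty$ and the places where $\rho$ ramifies.

Suppose $\chi_f$ ramifies outside $S_\rho$. Put $V=\rho\otimes\chi_f$, and let $\jmath:U\to\mathbb P^1$ be the complement of $S_\rho(f)$. Then $L(V,T)$ is the reversed characteristic polynomial of Frobenius on $H^1(\mathbb P^1_{\overline\F_q},\jmath_*V)$. This group injects into $H^1(U_{\overline\F_q},V)$, whose Frobenius invariants are a quotient of $H^1(G_{S_\rho(f)},V)$. Hence
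\[
H^1(G_{S_\rho(f)},V)=0\quad\Longrightarrow\quad L(V,1)\ne0.
\]

Both $V$ and $V^\vee(1)$ are pure of weight $-1$. By \cite[1.8.1]{D}, their inertia invariants at any place have weights at most $-1$. Local duality and the Euler characteristic formula then give $H^*(D_v,V)=0$. The same holds after any twist of finite order, which will give (A2).

\subsection{The lattices}\label{ss:lat}
Assume that $m>1$, or that $\ell$ is odd and $-1\in\rho(G)$. As a representation of the compact group $\mathcal G=\mu_d\cdot\rho(G)$ over $\Q_\ell(\zeta)$, the space $K^r$ is a sum of copies of one irreducible $V_0$. Up to scaling, $V_0$ has finitely many $\mathcal G$-stable lattices.

Let $g$ be a monic polynomial in which some prime outside $S_\rho$ has exponent prime to $d$, and put $S=S_\rho(g)$. Letting $G$ act through $\rho\otimes\chi_g$ makes each of the lattices a $G_S$-module $\T$. Inertia at the special prime maps onto $\mu_d$. So the image of $G$ is all of $\mathcal G$, and this remains true for $\T_h$ with $h\in\HH_n(S)$.

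The pairs $(\T,S)$ are admissible: in (A1) take for $\sigma$ a generator of $\mu_m$, or $-1$. They satisfy $N\ll_{\rho,d}\deg S$. Let $s(g)$ be the largest of their invariants $s$. Let $N'(g)$ be the total degree of the primes whose exponent in $g$ is not divisible by $m$. The $\ell$-part of $\mu_d$ acts trivially on the simple factors of $W$, so Lemma~\ref{lem:s} gives
\begin{equation}\label{eq:sg}
s(g)\ll_{\rho,d}N'(g)+\#S.
\end{equation}

\begin{prop}\label{prop:fiber}
In the situation of \ref{ss:lat}, given $\epsilon>0$ there is a constant $C$, independent of $g$, with the following property. We have $L(\rho\otimes\chi_{gh^{d/\ell}},1)\neq0$ for all but a proportion $\epsilon$ of $h\in\HH_n(S)$ in each of these cases:
\begin{enumerate}
\item[(i)] $\ell$ is odd and $n\ge C(s(g)^2+\log\deg S)$;
\item[(ii)] \textup{(a)} or \textup{(b)} of Theorem~\ref{thm:pos} holds and $n\ge C(s(g)+\log\deg S)$.
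\end{enumerate}
\end{prop}

\begin{proof}
If the $L$-value vanishes, then by \ref{ss:L} and Lemma~\ref{lem:full}, $h$ is $1$-exceptional for one of the finitely many $\T$. This proves (i). For (ii) we check the condition on $\delta_1+\delta_2$ in Theorem~\ref{thm:main}. Let $\omega$ generate $\mu_m$.

Suppose (b) holds. The eigenvalues of $\omega$ on $W$ lie in a single Frobenius orbit of primitive $m$-th roots of unity in $\overline\F_\ell$. No two of them have product $1$, so $\delta_1=\delta_2=0$.

Suppose (a) holds. Then $V_0=K^r$ and its cohomology is a $K$-vector space. So $h$ is $e$-exceptional with $e=[K:\Q_\ell(\zeta)]$. We have $W\cong(\O_K/\lambda)^r$. Its simple factors all have as endomorphism ring the residue field of $K$, and $W^\vee$ has simple socle. Hence
\[
\dim\operatorname{Hom}_G(W,W^\vee)\le\dim\O_K/\lambda=e.
\]
For odd $\ell$ this says $\delta_1+\delta_2\le e$.

For $\ell=2$ we have $\delta_1=\delta_2\le e$, and we must exclude equality. If it held, every invariant form would be symmetric. Applying this to an invariant form $b$ and to $b(\omega\,\cdot\,,\cdot\,)$ gives $b(\omega w,z)=b(w,\omega z)=b(\omega^{-1}w,z)$. Since $m>1$ is odd, $\omega-\omega^{-1}$ is a unit, so $b=0$. This contradicts $\delta_1=e$.
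\end{proof}

\subsection{Shapes}\label{ss:shape}
Write $f\in\FF_n$ as $\prod_{i=1}^{d-1}f_i^{\,i}$, with the $f_i$ monic, square free and pairwise coprime. Call the vector of degrees $\nu_i=\deg f_i$ the \emph{shape} of $f$.

Each shape occurs at most $q^n$ times. The generating series of the shapes is $\prod_P(1+\sum_iT_i^{\deg P})$. This is $\prod_i(1-qT_i)^{-1}$ times an Euler product which converges absolutely for $|T_i|<q^{-1/2}$ and is positive at $T_i=1/q$. So a shape occurs $\gg q^n$ times once all the $\nu_i$ are large.

It follows that $\#\FF_n\asymp n^{d-2}q^n$. The shapes with some $\nu_i<\theta n$ account for a proportion $O(\theta)+o(1)$. Those with $(\nu_i/n)$ in a given non-empty open subset of the simplex account for a proportion bounded away from $0$.

Fix an index $i\ne d-1$. Let $h$ be the part of $f_i$ prime to $S_\rho$, and put $g=f/h^i$ and $S=S_\rho(g)$. When $g$ is fixed, the shape is fixed, and $h$ runs over all of $\HH_{n'}(S)$ for some $n'\ge\nu_i-\deg S_\rho$. If $\nu_{d-1}>\deg S_\rho$, then $g$ satisfies the hypothesis of \ref{ss:lat}. We always have $\#S\ll n/\log n$.

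\subsection{Proof of Theorem~\ref{thm:pos}}
Take $i=d/\ell$, and let $\theta>0$ be small. Consider the shapes with $\nu_i>(1-\theta)n$ and all other degrees greater than $\theta n/2d$. They account for a proportion of $\FF_n$ bounded away from $0$. For these shapes $N'(g)\le\theta n$, so \eqref{eq:sg} gives $s(g)\ll\theta n+o(n)$. For small enough $\theta$, Proposition~\ref{prop:fiber}(ii) with $\epsilon=1/2$ applies to every such $g$.\qed

\subsection{Proof of Theorem~\ref{thm:one}}\label{ss:one}
We use the upper bound in Malle's conjecture over $\F_q(t)$, with extensions ordered by the product of their ramified primes; see \cite{ETW} and \cite[\S10]{LL}. Applied to all subgroups of a finite group $\Gamma$, it says the following.

\begin{quote}
There are constants $q_0$ and $B$, depending on $\Gamma$, such that for $q>q_0$ prime to $\#\Gamma$, the number of continuous homomorphisms $G\to\Gamma$ whose ramified places have total degree at most $\nu$ is $O(\nu^Bq^\nu)$.
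\end{quote}

For each lattice of \ref{ss:lat}, let $H$ be the image of $\rho(G)$ in $\GL(W)$, and put
\[
\Gamma=(W\oplus\F_\ell)\rtimes(\mu_d\times H).
\]
The order of $\Gamma$ is prime to $p$ and is bounded in terms of $d$ and $r[K:\Q_\ell]$. We take $q$ large enough for all these groups.

Since $\dim H^1(G_S,\F_\ell)=\#S$, a polynomial $g$ gives at least $\ell^{s}$ cocycles $G_S\to W\oplus\F_\ell$. Each defines a homomorphism $G_S\to\Gamma$, from which the cocycle and $\chi_g$, and hence $g$, can be recovered. Therefore
\[
\sum_{g\in\FF_\nu}\ell^{s(g)}\ll n^Bq^\nu\qquad(\nu\le n).
\]

Take $i=d/\ell$ in \ref{ss:shape}. Each $g\in\FF_\nu$ comes from at most $q^{n-\nu}$ elements $f\in\FF_n$. So the number of $f$ with $s(g)>n^{1/3}$ is $O(n^{B+1}\ell^{-n^{1/3}}q^n)$, which is negligible. Discard these, and also the shapes with some $\nu_{i'}<\theta n$. For large $n$, Proposition~\ref{prop:fiber}(i) applies to every remaining $g$. The proportion of vanishing twists is thus at most $\epsilon+O(\theta)+o(1)$, and $\epsilon$ and $\theta$ are arbitrary.\qed

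\begin{rem}\label{rem:tors}
The size of $q$ was used only to bound $s(g)$. By Proposition~\ref{prop:fiber}(ii), the proportion in Theorem~\ref{thm:pos} tends to $1$ for any $q$ for which $s(g)=o(n)$ holds for almost all $f\in\FF_n$. This would follow from the $\ell$-torsion conjecture for class groups of extensions of $F$ of bounded degree. We do not prove that bound here.
\end{rem}

\section{Application to elliptic curves}\label{s:ell}

\subsection{The hypotheses}\label{ss:ellhyp}
Let $\ell\mid q-1$ and suppose $E[\ell]$ is absolutely irreducible. The representation $V_\ell E$ is pure of weight $-1$, and $T=1$ corresponds to $s=1$. By Burnside's theorem and Nakayama's lemma, the image of $G$ spans $M_2(\Z_\ell)$. So (a) of Theorem~\ref{thm:pos} holds with $K=\Q_\ell(\mu_d)$, for any $d$.

The image of $G$ on $E[\ell]$ lies in $\mathrm{SL}_2(\F_\ell)$. If $\ell=2$ it is $S_3$, and (A1) holds with $\sigma$ of order $3$. If $\ell$ is odd, the image either is all of $\mathrm{SL}_2(\F_\ell)$, or has order prime to $\ell$ and an absolutely irreducible representation of degree $2$. In both cases it has even order, so it contains $-1$. Taking a limit of $\ell$-power powers of a lift shows that the $\ell$-adic image contains $-1$ too.

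\subsection{Proof of Theorem~\ref{thm:ell}(1)}
Take $\T=T_\ell E\otimes\O$, and let $S$ consist of $\infty$ and the bad places. This pair is admissible. Since $p>3$, the field $F(E[\ell])$ is tame over $F$, so $N\ll N_E$. Also $\#S\ll N_E/\log N_E$.

Each $H^1(D_v,E[\ell])$ has dimension at most $4$, so
\[
\dim\Sel_\ell(E)\le s\le\dim\Sel_\ell(E)+5\,\#S.
\]
Lemma~\ref{lem:s} gives $s\ll N_E$, which justifies the comment made after the theorem.

As $W=E[\ell]$ is irreducible, every non-zero class in $H^1(G,W)$ is full. So $H^1(G_{S(h)},\T_h)$ contains a full class whenever it is non-zero. The invariant forms on $W$ are the multiples of the Weil pairing.

If $\ell$ is odd, then $\delta_1+\delta_2=1$. We apply Theorem~\ref{thm:main}(ii) with $e=1$ and conclude by \ref{ss:L}.

If $\ell=2$, then $\delta_1+\delta_2=2$, and we apply it with $e=2$. For all but a proportion $\epsilon$ of $h$, the group $H^1(G_{S(h)},V_2E_h)$ has dimension at most $1$. It contains $E_h(F)\otimes\Q_2$, which bounds the rank. By \ref{ss:L}, Frobenius has at most one Jordan block for the eigenvalue $1$ on $H^1(\mathbb P^1_{\overline\F_q},\jmath_*V_2E_h)$. It acts orthogonally, so blocks of even size occur in pairs. The order of vanishing at $s=1$ is therefore $0$ or odd, and it is $0$ when the root number is $+1$.\qed

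\subsection{Proof of Theorem~\ref{thm:ell}(2)}
The ratio is a product of $d-1$ twists of $L(E,s)$. Each is the twist by the character attached to $f^{1/d'}$, for some divisor $d'>1$ of $d$ and some identification of the $d'$-th roots of unity. It suffices to show that each factor vanishes for a small proportion of the $f$ under consideration.

Fix $d'$, and let $\ell$ be its least prime factor. Choose $i$ with $0<i<d$ which is congruent to $d'/\ell$ modulo the $\ell$-part of $d$ and to $0$ modulo the prime-to-$\ell$ part. Then $i\equiv d'/\ell\pmod{d'}$ and $i\ne d-1$. Write $f=gh^i$ as in \ref{ss:shape}. By \ref{ss:ellhyp}, we are in the situation of \ref{ss:lat} and Proposition~\ref{prop:fiber}, with $d'$ in place of $d$.

Suppose first that $q$ is large and that $p\nmid\ell^2-1$ for all $\ell\mid d$. Then the image of $G$ in $\GL_2(\Z_\ell)$ has order prime to $p$. The argument of \ref{ss:one} applies, with $\mu_d$ acting on $W$ through its quotient $\mu_{d'}$. It shows that each factor vanishes with density zero.

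For general $q$, let $\ell(i')$ be the largest prime dividing the order of $i'$ in $\Z/d\Z$. For our index we have $\ell(i)=\ell$. A factor $f_{i'}$ contributes to $N'(g)$ only if $i'$ is not divisible by the prime-to-$\ell$ part of $d'$, and this forces $\ell(i')>\ell$.

Let $A$ be large, and then let $\theta$ be small. Consider the shapes in which every degree exceeds $\theta n$ and
\[
\nu_{i'}>A\,\nu_{i''}\quad\text{whenever }\ell(i')<\ell(i'').
\]
These conditions do not depend on $d'$, and they define a non-empty open subset of the simplex. For such shapes, \eqref{eq:sg} gives $s(g)\ll\nu_i/A+o(n)$. If $A$ is large enough, Proposition~\ref{prop:fiber}(ii) with $\epsilon=1/2d$ applies to every factor. So the ratio is non-zero at $s=1$ for at least half of the $f$ of these shapes.\qed

\end{document}
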